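\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\Hs}{\mathsf H}
\newcommand{\II}{\mathbb I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fd}{\mathfrak d}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\sF}{\mathsf F}
\newcommand{\jb}[1]{\langle #1\rangle}
\title[Scales and trajectories of multi-solitons]{The scales and trajectories of ground state multi-solitons for the quintic, focusing semilinear wave equation on $\R^{1+3}$}
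\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We study finite energy solutions of the focusing energy critical wave equation on $\R^{1+3}$, without symmetry, which resolve into radiation and finitely many ground states with distinct velocities. We determine exactly which length scales $\lambda_j(t)$ and trajectories $X_j(t)$ occur, both for global solutions and at a type II blow-up point. Up to errors which are invisible in the energy norm, they are those for which
$$\int\Big(\frac{\lambda_j'(t)^2}{\lambda_j(t)}+|X_j''(t)|\Big)dt<\infty\quad\text{for each }j.$$
In particular, there is no relation between the scale and the trajectory of a soliton, or between different solitons, and the signs and velocities are arbitrary. Both directions follow from one linear estimate, proven in the Lax--Phillips representation. In the construction, the scales are controlled by the linear effect of incoming radiation, and the trajectories by its pressure.
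\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper concerns real solutions, with no symmetry assumption, of
\begin{equation}\label{slw}-\partial_t^2u+\Delta u+u^5=0,\qquad x\in\R^3.\end{equation}
A solution is a function $u\in L^5_{loc}L^{10}_x$ with $\vec u=(u,\partial_tu)$ continuous in $\mathcal H=\dot H^1\times L^2$. A free wave is a finite energy solution of $-\partial_t^2v+\Delta v=0$. The Aubin--Talenti soliton and its Lorentz boosts are
$$Q(y)=(1+|y|^2/3)^{-1/2},\qquad Q_p(y)=Q\big((\mathrm{Id}-p\otimes p)^{-1/2}y\big),\quad |p|<1.$$
The traveling wave with scale $\lambda$, center $X$ and velocity $p$ has Cauchy data
$$\vec Q[\lambda,X,p]=\big(\lambda^{-1/2}Q_p,\ -\lambda^{-3/2}p\cdot\nabla Q_p\big)\Big(\frac{x-X}{\lambda}\Big).$$
Let $T_+=\infty$ (global solutions) or $T_+=0$ (blow-up at the origin of space-time). We study solutions on $[T_0,T_+)$ such that, as $t\to T_+$,
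\begin{gather}
\label{res}\Big\|\vec u(t)-\sum_{j=1}^N\iota_j\vec Q[\lambda_j(t),X_j(t),\ell_j]-\vec v_{rad}(t)\Big\|_{\mathcal H}\to0,\\
\label{sep}\lambda_j(t)=o(|t|),\qquad X_j(t)=\ell_jt+o(|t|).
\end{gather}
Here $v_{rad}$ is a free wave, $\iota_j=\pm1$, and the velocities $\ell_j$ are distinct points of the open unit ball.

This is the form predicted by soliton resolution when there is one ground state at each velocity. Resolution is due to Duyckaerts, Kenig and Merle \cite{dkm} in the radial case, where Shen \cite{shen} has shown that there is at most one soliton. Without symmetry, see \cite{dkmnr} for small type II blow-up and \cite{djkm} for resolution along a sequence of times. Recently, Chen, Holmer and Shen \cite[Corollary 1.7]{chs2} obtained \eqref{res} and \eqref{sep} for all bounded, global, non-scattering solutions whose rest mass at each velocity is less than twice that of $Q$.

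These theorems leave open which functions $\lambda_j,X_j$ can appear. For one radial soliton and $T_+=\infty$, Donninger and Krieger \cite{dk} obtained $\lambda=t^\mu$ with $|\mu|$ small. Pillai \cite{pillai} obtained a symbol class of scales, including oscillatory ones, subject to smallness of $t\lambda'/\lambda$ and $t^2\lambda''/\lambda$. For $T_+=0$, the rates $|t|^{1+\nu}$, $\nu>0$, were constructed in \cite{kst,ks}, and some oscillatory rates in \cite{dhks}. We give a necessary and sufficient condition, for any number of solitons.

Our admissible class $\Lambda$ is the set of smooth pairs $(\lambda,X):[T,T_+)\to(0,\infty)\times\R^3$, for some $T$, such that
\begin{equation}\label{adm}\int_T^{T_+}\Big(\frac{\lambda'(t)^2}{\lambda(t)}+|X''(t)|\Big)dt<\infty.\end{equation}
Two pairs are \emph{equivalent} if $\tilde\lambda/\lambda\to1$ and $|\tilde X-X|/\lambda\to0$ as $t\to T_+$. Note that \eqref{res} does not distinguish between equivalent pairs. Our result is the following.

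\begin{theorem}\label{mainthm}
Let $T_+\in\{0,\infty\}$, $N\ge1$, $\iota_j\in\{\pm1\}$, and let $\ell_1,\dots,\ell_N$ be distinct with $|\ell_j|<1$. Let $\lambda_j>0$ and $X_j$ be functions defined for $t<T_+$ near $T_+$ and satisfying \eqref{sep}. The following are equivalent.
\begin{enumerate}
\item[(i)] There are $T_0<T_+$, a solution $u$ of \eqref{slw} on $[T_0,T_+)$, and a free wave $v_{rad}$ for which \eqref{res} holds.
\item[(ii)] Each pair $(\lambda_j,X_j)$ is equivalent to an element of $\Lambda$.
\end{enumerate}
\end{theorem}

\noindent\emph{Remark 1} (Scales). For $T_+=\infty$, the admissible scales include those of \cite{dk,pillai}, as well as $t^\mu$ for every $\mu<1$, and $e^{-t}$. For $T_+=0$, they include those of \cite{kst,ks,dhks}, and $e^{-1/|t|}$. By Hardy's inequality, (ii) and \eqref{sep} imply $\int\lambda_jt^{-2}dt<\infty$. Hence, in both cases, the scale $|t|/\big|\log|t|\big|^b$ occurs if and only if $b>1$.

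\medskip\noindent\emph{Remark 2} (Trajectories). The only constraint on a trajectory is finite total acceleration. For example, if $0\le a<1$ and $b>0$, a soliton of size one can follow $X(t)=(t^a\sin(t^b),0,0)$ if and only if $a+2b<1$. (For necessity, compare mean velocities over consecutive half periods.) Any infinite polygonal path has finite total acceleration if it is traversed slowly enough. So there is a one-soliton solution with $\lambda(t)=e^{-t}$ which concentrates at \emph{every} point of $\R^3$, along a sequence of times depending on the point.

\medskip\noindent\emph{Remark 3} (Several solitons). Condition (ii) concerns one soliton at a time, although the solitons interact through tails of size $\lambda_j^{1/2}/|x-X_j|$. For instance, some solitons may concentrate exponentially fast while others spread almost self-similarly. When $T_+=0$, any number of solitons, with any signs, distinct velocities and unrelated admissible rates, can collapse to one point.

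\medskip\noindent\emph{Remark 4} (Limitations). The theorem is a statement in the energy space. Unlike \cite{pillai}, it gives no formula for $v_{rad}$, no additional regularity, and no rate in \eqref{res}. We do not treat excited states, or solitons with equal velocities. For the latter, \cite{shen} shows that there are further obstructions in the radial case.

\medskip
We now mention other related works. In dimension three, Kadar constructed multi-solitons \cite{kad1}, and solutions in which several solitons collapse to one point at power rates \cite{kad2}. In dimension five, Martel and Merle constructed multi-solitons \cite{mm1} and classified a family of them \cite{mm2}. We are not aware of a previous characterization of scales and trajectories for \eqref{slw}.

Several of our tools come from earlier work. We use the translation representation of Lax and Phillips \cite{lp}. Choosing the radiation according to the desired scale is the point of view of \cite{pillai}. Packets of radiation which act at quadratic order were used by Chen, Holmer and Shen \cite{chs1} to change the shape of a sign-changing soliton. Lemma \ref{basic} is related to the reversed Strichartz estimates of \cite{bg,chen}. Proposition \ref{two} is in the spirit of the channels of energy of \cite{dkm} and the two-ended estimate of \cite{chs2}. Corollary \ref{solve} follows from it by the duality between observability and controllability \cite{lions}.

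\section{Notation}
Constants may depend on $\ell_1,\dots,\ell_N$, but never on the time interval. We write $c_j=c_j(\theta)=1-\ell_j\cdot\theta$.

\subsection{The translation representation}
Let $\Hs=L^2(\R\times\Sp)$, with variables $(z,\theta)$ and norm $\|\cdot\|$. Let $\Hs_\pm$ have the norm $\|\jb z^{\pm1}h\|$. The \emph{mean} of $f\in\Hs_+$ is $\bar f(\theta)=\int f\,dz$. With $c_*=(8\pi^2)^{-1/2}$, let
$$Bh(y)=c_*\int_{\Sp}h(y\cdot\theta,\theta)d\theta,\qquad B^*F(z,\theta)=c_*\int_{y\cdot\theta=z}F,\qquad J=\partial_zB^*,\qquad J^*=-B\partial_z.$$
By \cite[Chapter IV]{lp}, the map $\mathcal U(u_0,u_1)=Ju_1-\partial_z^2B^*u_0$ is unitary from $\mathcal H$ onto $\Hs$. Its inverse is $h\mapsto(Bh,J^*h)$, and it conjugates the free wave group to $h\mapsto h(z-t,\theta)$. In particular, $J$ is an isometry and $BJ=0$. Also, $\nabla Bh=-J^*(\theta h)$. For $k>0$,
\begin{equation}\label{wt}\|\jb z^kJF\|\le\|\jb y^kF\|_{L^2},\qquad\|\jb z^kB^*F\|\lesssim\|\jb y^{k+1}F\|_{L^2}.\end{equation}
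The first inequality holds because $JF$ on $|z|>r$ depends only on $F$ on $|y|>r$. The second is Cauchy--Schwarz on planes. If $\jb yF\in L^2$, then $JF$ has mean zero. By duality,
\begin{equation}\label{wt2}\|\jb y^{-1}J^*h\|_{L^2}+\|\jb y^{-2}Bh\|_{H^1}\lesssim\|h\|_{\Hs_-}.\end{equation}

\subsection{The soliton}
Let $g_p=\mathcal U\vec Q[1,0,p]$. The traveling wave equation is $(1-p\cdot\theta)g_p=B^*(Q_p^5)$. With $r^2=1-(p\cdot\theta)^2$, this gives
$$g_p=\frac{2\pi c_*\sqrt{1-|p|^2}}{(1-p\cdot\theta)r}\Big(1+\frac{z^2}{3r^2}\Big)^{-3/2},\qquad\bar g_p=C\,\frac{\sqrt{1-|p|^2}}{1-p\cdot\theta},\quad C>0.$$
Thus the soliton is localized in this representation. Its momentum
$$\mathcal P(p)=\tfrac12\int\theta g_p^2=\tfrac13\|\nabla Q\|_{L^2}^2\frac p{\sqrt{1-|p|^2}}$$
is a diffeomorphism of the unit ball onto $\R^3$. Define
$$V_p=5Q_p^4,\quad K_p=JV_pB,\quad\cM_p=1-p\cdot\theta-B^*V_pB,\quad\cA_p=-\partial_z\cM_p=-(1-p\cdot\theta)\partial_z+K_p.$$
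By \eqref{wt}, \eqref{wt2} and Rellich's theorem, $K_p:\Hs_-\to\Hs_+$ is compact. It is locally Lipschitz in $p$. Let $e_0=(\frac12+z\partial_z)g_p$ and $e=(e_1,e_2,e_3)=\theta\partial_zg_p$. Differentiating the traveling wave equation gives
\begin{equation}\label{modes}\cM_pe_k=0\quad(0\le k\le3),\qquad\cM_p\partial_pg_p=\theta g_p,\qquad\cA_p\partial_pg_p=-e,\qquad\cA_p^*(\theta g_p)=0,\end{equation}
where $\cA_p^*=\cM_p\partial_z$. For $m=(\beta,\xi,\alpha)\in\R\times\R^3\times\R^3$, let $E_pm=\beta e_0+\xi\cdot e-\alpha\cdot\partial_pg_p$. Then
\begin{equation}\label{mean}\overline{E_pm}=-\bar g_p\Big(\frac\beta2+\frac{\alpha\cdot\theta}{1-p\cdot\theta}-\frac{\alpha\cdot p}{1-|p|^2}\Big).\end{equation}
This is $(1-p\cdot\theta)^{-2}$ times an affine function of $\theta$, and it vanishes only if $\beta=\alpha=0$. In particular, $E_p$ is injective. We write $\Theta_ph=\jb{h,\theta g_p}\cdot b_p$ for the orthogonal projection onto the span of the three functions $\theta_ig_p$, where $b_p$ is the dual basis.

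\subsection{Configurations and norms}
Let $\II=(0,\infty)$ if $T_+=\infty$, and $\II=(-\infty,0)$ if $T_+=0$. Given $C^1$ functions $(\lambda_j,X_j,p_j)$ on $I=[T_0,T_1]\subset\II$, put
$$\tau_j(t)=\int_{T_0}^t\frac{ds}{\lambda_j(s)},\qquad m_j=(\beta_j,\xi_j,\alpha_j)=(\lambda_j',\,X_j'-p_j,\,\lambda_jp_j').$$
Primes are $t$ derivatives. The notation $L^q_j$ refers to the measure $d\tau_j$. We call these functions a \emph{$\kappa$-configuration} if, for each $j$,
$$\sup_I\Big(\frac{\lambda_j}{|t|}+\Big|\frac{X_j}t-\ell_j\Big|+|p_j-\ell_j|\Big)+\|(\beta_j,\xi_j)\|_{L^2_j}\le\kappa.$$
Throughout, $\kappa$ is small, and $o_\kappa(1)$ tends to zero with $\kappa$, uniformly over such configurations.

The \emph{profile} of a path $\vec u(t)\in\mathcal H$ is $\Gamma(t)(\sigma,\theta)=\mathcal U\vec u(t)(\sigma+t,\theta)$. The first component of the path with profile $G$ is
$$[G](t,x)=c_*\int G(t)(x\cdot\theta-t,\theta)d\theta.$$
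Free waves have constant profiles. Equation \eqref{slw} becomes $\Gamma'=\cJ(u^5)$, where $\cJ F(\sigma,\theta)=JF(\sigma+t,\theta)$. Define unitary operators
$$D_j(t)h(\sigma,\theta)=\iota_j\lambda_j^{-1/2}h\Big(\frac{\sigma+t-X_j\cdot\theta}{\lambda_j},\theta\Big).$$
Given $G$, we always write $h_j=D_j^{-1}G$. Then $Bh_j(y)=\iota_j\lambda_j^{1/2}[G](t,X_j+\lambda_jy)$, and
\begin{gather}\label{frame}\partial_{\tau_j}h_j=-(1-X_j'\cdot\theta)\partial_zh_j+\beta_j(\tfrac12+z\partial_z)h_j+\lambda_jD_j^{-1}G',\\
\notag\cJ F=\lambda_j^{-1}D_jJ\big(\iota_j\lambda_j^{5/2}F(X_j+\lambda_j\,\cdot)\big).\end{gather}
The soliton $\iota_j\vec Q[\lambda_j,X_j,p_j]$ has profile $D_jg_{p_j}$. Writing $S_j=[D_jg_{p_j}]$, we have
\begin{equation}\label{soleq}(D_jg_{p_j})'=\cJ(S_j^5)-\lambda_j^{-1}D_jE_{p_j}m_j.\end{equation}
For $j\ne k$, the image of $d\theta$ under $\theta\mapsto(X_j-X_k)\cdot\theta$ has density $O(1/|t|)$. Therefore
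\begin{equation}\label{overlap}|\jb{D_j\psi,D_k\phi}|\lesssim\sqrt{\lambda_j\lambda_k}/|t|\qquad\text{if }|\psi|+|\phi|\lesssim\jb z^{-2}.\end{equation}
Finally, our norms for solutions and for sources on $I$ are
\begin{align*}
\|G\|_Z&=\sup_I\|G\|+\sum_j\|h_j\|_{L^2_j\Hs_-}+\|[G]\|_{L^5L^{10}},\\
\|F\|_Y&=\inf\Big\{\|F_0\|_{L^1(dt;\Hs)}+\sum_j\|f_j\|_{L^2_j\Hs_+}:\ F=F_0+\sum_j\lambda_j^{-1}D_jf_j\Big\}.
\end{align*}

\section{Summary of the Proof}
The discussion in this section is heuristic. From far away, a soliton looks like a point charge of strength $\sqrt\lambda$. Changing this charge exchanges an amount of energy comparable to $\int((\sqrt\lambda)')^2dt$ with the radiation, which explains the first term in \eqref{adm}. On the other hand, $\cA_p^*(\theta g_p)=0$, so radiation transfers no net momentum at linear order. At quadratic order it exerts a force which is integrable in time. This explains the second term.

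In the translation representation, the linearized equation is a transport equation with a compact perturbation at each soliton. Proposition \ref{two} bounds a solution by its source and by its energy at \emph{both} ends of the time interval. For this estimate, the negative eigenvalue and the zero resonance of $-\Delta-5Q^4$ are harmless. The only obstructions come from finite energy eigenfunctions with imaginary eigenvalue, and these are removed by finite rank modifications.

The interaction between different solitons is not small. However, it acts only through the means of the sources, and only on time scales comparable to $|t|$. We diagonalize it with the Mellin transform. Since the velocities are distinct, the waves emitted by different solitons on these time scales cannot cancel.

For (ii)$\Rightarrow$(i), we prescribe the parameters and solve \eqref{slw} with an artificial force on each soliton, using the dual form of Proposition \ref{two}. Our ansatz contains a train of wave packets, one group for each block of length $O(1)$ in $\tau_j$. The packets are built from two crossing plane waves, whose interference pattern pushes the soliton in a chosen direction. Schauder's theorem selects amplitudes for which the momentum balance holds on every block. The artificial force then disappears as $T_1\to T_+$.

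For (i)$\Rightarrow$(ii), Proposition \ref{two} gives $\beta_j\in L^2_j$. The momentum balance shows that $X_j'$ is the sum of a function of bounded variation and a function in $L^2_j$. The latter is removed by moving $X_j$ by $o(\lambda_j)$.

\section{Linear Estimates}
\subsection{Estimates near one soliton}
\begin{lemma}\label{basic}
We have $\|G\|_Z\lesssim\|G(T_0)\|+\|G'\|_Y$. If $f$ vanishes for $|z|<R$, then
$$\Big\|\int_ID_jf\,d\tau_j\Big\|\lesssim(\jb R^{-1}+\kappa^2)^{1/2}\|f\|_{L^2_j\Hs_+}.$$
\end{lemma}
\begin{proof}
Drop $j$ and fix $(\sigma,\theta)$. The characteristic $z=(\sigma+t-X\cdot\theta)/\lambda$ satisfies $dz/d\tau=1-p\cdot\theta-\xi\cdot\theta-\beta z$. Let $w(z)=\mathbf 1_{|z|\ge R}\jb z^{-2}$, and let $W$ be a primitive of $w$. Since $w\jb z^2\le1$,
\begin{equation}\label{char}\frac d{d\tau}W(z)\ge cw(z)-C(\beta^2+|\xi|^2),\qquad\text{so}\qquad\int w(z)d\tau\lesssim\jb R^{-1}+\kappa^2.\end{equation}
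Cauchy--Schwarz in $\tau$, for each $(\sigma,\theta)$, bounds $\|\int|Df|d\tau\|$ by the right-hand side of the second claim.

Taking $R=0$, the function $H=|G(T_0)|+\int_I|G'|dt$ satisfies $\|H\|\lesssim\|G(T_0)\|+\|G'\|_Y$. We have $|G(t)|\le H$ pointwise, so \eqref{char} gives $\|h_j\|_{L^2_j\Hs_-}\lesssim\|H\|$. Also, $|[G]|\le[H]$, and $[H]$ is a free wave. The Strichartz estimate \cite{gv}, $\|[H]\|_{L^5L^{10}}\lesssim\|H\|$, finishes the proof.
\end{proof}

Fix $j$ and drop it from the notation. Extend the frame to all $\tau\in\R$ by keeping $\lambda$ constant and $X'=p=\ell$ outside $I$. Then \eqref{char} still holds. Let
\begin{align*}
T^+f&=D^{-1}\int_{-\infty}^\tau Df,&\rho^+(\omega)f&=\int_0^\infty e^{-i\omega s}f(z-cs,\theta)ds,\\
T^-f&=-D^{-1}\int_\tau^\infty Df,&\rho^-(\omega)f&=-\int_{-\infty}^0e^{-i\omega s}f(z-cs,\theta)ds.
\end{align*}
The operators $T^\pm:L^2\Hs_+\to L^2\Hs_-$ and $\rho^\pm(\omega):\Hs_+\to\Hs_-$ are uniformly bounded, and $(i\omega+c\partial_z)\rho^\pm f=f$. If $\beta=0$ and $X'=\ell$, then $T^\pm$ is the Fourier multiplier in $\tau$ with symbol $\rho^\pm$.

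Below, $\sa$ denotes a compact operator from $\Hs_-$ to a Hilbert space, and $\sbb$ a compact operator from a Hilbert space to $\Hs_+$. These are norm limits of sums of operators of the form $\jb{\cdot,\psi}$ and $\phi$, respectively, with $\psi,\phi\in C_c^\infty(\R\times\Sp)$. We refer to this as \emph{reduction to rank one}.

\begin{lemma}\label{freeze}
The symbol $\sa\rho^\pm(\omega)\sbb$ is norm continuous and tends to zero as $|\omega|\to\infty$. The corresponding multiplier differs from $\sa T^\pm\sbb$ by $o_\kappa(1)$ in $L^2$ operator norm.
\end{lemma}
\begin{proof}
Reduce to rank one, with $\psi,\phi$ supported in $|z|\le R$. The first claim is then the Riemann--Lebesgue lemma.

For the second, the kernel is $\pm\jb{D(\tau')\phi,D(\tau)\psi}$, restricted to $\pm(\tau-\tau')>0$. It vanishes unless some characteristic has $|z|\le R$ at both times. By \eqref{char}, $\arctan z$ cannot decrease by more than $C\kappa^2$. So, for small $\kappa$, this characteristic stays in $|z|\le2R$ in between, and \eqref{char} gives $|\tau-\tau'|\le C_R$. On such intervals, $\lambda(\tau)/\lambda(\tau')=1+o_\kappa(1)$, and the mean of $X'$ is $\ell+o_\kappa(1)$. Hence $\jb{D(\tau')\phi,D(\tau)\psi}$ converges uniformly to $\jb{\phi(\cdot-c(\tau-\tau')),\psi}$. Schur's test concludes the proof.
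\end{proof}

\subsection{Interactions between solitons}
The Mellin transform $\hat\mu(\nu)=\int_\II\mu(t)|t|^{-1/2-i\nu}dt$ is a multiple of a unitary map on $L^2(\II)$. Let $P_\Omega$ be the projection onto $|\nu|\le\Omega$. For $f\in L^2_k\Hs_+$, define
$$G_f(t)=\int_{T_0}^tD_kf\,d\tau_k,\qquad O_f=G_f(T_1),\qquad\mu_f=\mathbf 1_I\lambda_k^{-1/2}\bar f\in L^2(\II\times\Sp).$$

\begin{lemma}\label{inter}
\emph{(a)} Let $j\ne k$, and fix $\sa,\sbb$ and $\eta>0$. For all large $\Omega$ and small $\kappa$, if $f=\sbb w$, and $G=G_f$ or $G\equiv O_f$, then
$$\|\sa D_j^{-1}G\|_{L^2_j}\le\eta\|w\|_{L^2_k}+C\|P_\Omega\mu_f\|_{L^2},$$
where $C$ depends only on $\sa$.

\emph{(b)} Fix $n\in\{1,2\}$ and $\Omega$. Suppose that $f_k\in L^2_k\Hs_+$, and that $c_k^n\bar f_k$ is affine in $\theta$, for each $k$ and $t$. Then
$$\sum_k\|P_\Omega\mu_{f_k}\|_{L^2}\le C_\Omega\Big\|\sum_kO_{f_k}\Big\|+o_\kappa(1)\sum_k\|f_k\|_{L^2_k\Hs_+}.$$
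\end{lemma}
\begin{proof}
(a) We treat $G_f$. For $O_f$, omit the indicator functions. Define
$$\mathcal K\mu(t)=\iota_j\iota_k\,\sa\big(c_k^{-1}\mu(tc_j/c_k,\theta)\mathbf 1_{tc_j/c_k<t}\big),$$
where the argument of $\sa$ is regarded as an element of $\Hs_-$ independent of $z$. This operator is bounded on $L^2(dt)$, and commutes with dilations of $t$. We claim that
\begin{equation}\label{limitop}\|\lambda_j^{-1/2}\sa D_j^{-1}G_f-\mathcal K\mu_f\|_{L^2(I,dt)}\le o_\kappa(1)\|w\|_{L^2_k}.\end{equation}
By Lemma \ref{basic}, we may reduce to rank one. As operators acting on $\lambda_k^{-1/2}w\in L^2(ds)$, the two terms have kernels equal to $\iota_j\iota_k\mathbf 1_{s<t}$ times
$$\iiint\psi(z,\theta)\phi(z',\theta)\,\delta\big(t-s-\lambda_j(t)z+\lambda_k(s)z'-(X_j(t)-X_k(s))\cdot\theta\big)\,dz\,dz'd\theta$$
and
$$\int\bar\psi(\theta)\bar\phi(\theta)\,\delta\big(t-s-(\ell_jt-\ell_ks)\cdot\theta\big)d\theta.$$
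Both are supported where $s/t\in[C^{-1},C]$. On the support, $|X_j(t)-X_k(s)|\gtrsim|t|$, since $\ell_j\ne\ell_k$ and $|\ell_k|<1$. The integral $\int\chi(\theta)\delta(r-\Delta\cdot\theta)d\theta$ is $2\pi/|\Delta|$ times the average of $\chi$ over a circle if $|r|<|\Delta|$, and is zero if $|r|>|\Delta|$. So both kernels are $O(1/|t|)$. Their difference is $o_\kappa(1)/|t|$ outside any fixed neighborhood of the at most two ratios $s/t$ for which $|t-s|=|\ell_jt-\ell_ks|$. Schur's test with the weight $|t|^{-1/2}$ proves \eqref{limitop}.

The map $\lambda_k^{-1/2}w\mapsto\mathcal K\mu_f$ is a Mellin multiplier. In the rank one case, its symbol is the Mellin transform of a bounded, compactly supported function on $(0,\infty)$. So in general the symbol tends to zero in norm as $|\nu|\to\infty$. Thus $\|\mathcal K(1-P_\Omega)\mu_f\|\le\frac\eta2\|w\|_{L^2_k}$ for large $\Omega$, which proves (a).

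(b) Let $\mathsf P$ be the operator on $L^2(\II)$ with kernel $\chi(\sigma/\sigma')/|\sigma'|$. Here $\chi\in C_c^\infty(0,\infty)$ is chosen so that the Mellin symbol of $\mathsf P$ does not vanish on $[-\Omega,\Omega]$. We claim that, for $f\in L^2_k\Hs_+$,
\begin{equation}\label{slow}\big\|\mathsf P\big(O_f(-\sigma,\theta)-\iota_kc_k^{-1}\mu_f(\sigma/c_k,\theta)\big)\big\|_{L^2(\II\times\Sp)}\le o_\kappa(1)\|f\|_{L^2_k\Hs_+}.\end{equation}
By the second part of Lemma \ref{basic}, we may assume that $f$ is supported in $|z|\le R$. The first term is
$$\iota_k\iint\mathsf P(\sigma,\,t-X_k\cdot\theta-\lambda_kz)\,\lambda_k^{-1/2}f(t,z,\theta)\,dz\,dt.$$
The second term is the same integral with $\mathsf P(\sigma,c_kt)$. The two kernels differ by $O(\kappa\jb R/|t|)$, and are supported where $\sigma\sim t$. Schur's test gives \eqref{slow}.

Write $\hat\mu_{f_k}(\nu,\theta)=c_k^{-n}A_k(\nu,\theta)$, with $A_k$ affine in $\theta$. The Mellin transform of $\sum_k\iota_kc_k^{-1}\mu_{f_k}(\sigma/c_k,\theta)$ is $\sum_k\iota_kc_k^{-s}A_k$, where $s=n+\frac12+i\nu$. By \eqref{slow} and compactness of $[-\Omega,\Omega]$, it suffices to show that $\sum_kc_k^{-s}A_k\equiv0$ on $\Sp$ forces all $A_k=0$.

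Restrict to a great circle $\{|\zeta|=1\}\subset\mathbb C$, in a plane on which the $\ell_k$ have distinct projections $a_k\in\mathbb C$. Then $c_k=1-(\bar a_k\zeta+a_k/\zeta)/2$. If $a_k\ne0$, this function has exactly one zero in the punctured unit disc, namely $a_k/(1+\sqrt{1-|a_k|^2})$. These zeros are simple and distinct. Analytic continuation around the $k$th zero multiplies the $k$th term by $e^{-2\pi is}\ne1$, and fixes the others. So $A_k=0$ on the circle whenever $a_k\ne0$. At most one term remains, so it also vanishes. Since almost every great circle can be used, all $A_k$ vanish.
\end{proof}

\subsection{The two-ended estimate}
We call a family of operators $L_j:\Hs_-\to\Hs_+$ \emph{regular} if, for some $n\in\{1,2\}$ and all $j$:
\begin{enumerate}
\item $L_j$ is compact, with range in $\jb z^{-2}\Hs$;
\item $c_j^n\overline{L_jh}$ is affine in $\theta$ for every $h$;
\item $-c_j\partial_z+L_j$ has no eigenfunction in the complexification of $\Hs$ with eigenvalue in $i\R$.
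\end{enumerate}
Given any family $L_j$, we write $\cL G=\sum_j\lambda_j^{-1}D_jL_jD_j^{-1}G$.

\begin{proposition}\label{two}
If $(L_j)$ is regular and $\kappa$ is small enough, then
$$\|G\|_Z\lesssim\|G(T_0)\|+\|G(T_1)\|+\|G'-\cL G\|_Y.$$
\end{proposition}
\begin{proof}
Let $\varrho$ be the right-hand side. By polar decomposition, $L_j=\sbb_j\sa_j$ with both factors compact. Put
$$w_j=\mathbf 1_I\sa_jh_j,\qquad f_j=\sbb_jw_j,\qquad O_j=O_{f_j},\qquad\mathcal W=\sum_j\|w_j\|_{L^2_j}.$$
By Lemma \ref{basic}, $G=G_0+\sum_kG_{f_k}$ with $\|G_0\|_Z\lesssim\varrho$. In particular, $\|\sum_kO_k\|\lesssim\varrho$. It suffices to show $\mathcal W\lesssim\varrho$.

Fix $\eta\in(0,1)$. Combining both parts of Lemma \ref{inter}, we get, for $j\ne k$ and small $\kappa$,
$$\|\sa_jD_j^{-1}G_{f_k}\|_{L^2_j}+\|\sbb_j^*D_j^{-1}O_k\|_{L^2_j}\le\eta\mathcal W+C_\eta\varrho.$$
Since $\jb{O_j,O_k}=\int\jb{w_j,\sbb_j^*D_j^{-1}O_k}d\tau_j$, expanding $\|\sum_kO_k\|^2$ gives $\|O_j\|\lesssim\sqrt\eta\,\mathcal W+C_\eta\varrho$.

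Fix $j$, drop it from the notation, and extend the frame to $\tau\in\R$. On $I$, we have $w-\sa T^+\sbb w=\sa D^{-1}(G_0+\sum_{k\ne j}G_{f_k})$. This difference is zero before $I$, and is $-\sa D^{-1}O_j$ after $I$. Also, $(T^+-T^-)\sbb w=D^{-1}O_j$. Let $\mathsf c$ be an injective compact operator on $\Hs_-$. By \eqref{char},
\begin{equation}\label{col}\|w-\sa T^+\sbb w\|_{L^2(\R)}+\|\mathsf c(T^+-T^-)\sbb w\|_{L^2(\R)}\lesssim\sqrt\eta\,\mathcal W+C_\eta\varrho.\end{equation}

Consider the symbol $\mathsf S(\omega)=\big(1-\sa\rho^+\sbb,\ \mathsf c(\rho^+-\rho^-)\sbb\big)$. Suppose $\mathsf S(\omega)w_*=0$. Then $h=\rho^+\sbb w_*$ satisfies $w_*=\sa h$ and $h=\rho^+Lh=\rho^-Lh$. Using the first formula for $z<0$ and the second for $z>0$, property (1) gives $\|h(z,\cdot)\|_{L^2(\Sp)}\lesssim\jb z^{-3/2}$. So $h\in\Hs$, and $h=0$ by (3). Thus $\mathsf S(\omega)$ is injective. Being a compact perturbation of $(1,0)$, it is bounded below.

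By Lemma \ref{freeze}, this bound is uniform in $\omega$, and the left-hand side of \eqref{col} is $\gtrsim\|w\|_{L^2}$ for small $\kappa$. The constant does not depend on $\eta$. Sum over $j$ and take $\eta$ small.
\end{proof}

\begin{corollary}\label{solve}
Suppose $(-L_j^*)$ is regular and $\kappa$ is small enough. There is a linear map $\mathcal S:Y\to Z$, bounded uniformly over $\kappa$-configurations, such that $G=\mathcal SF$ solves $G'=\cL G+F$.
\end{corollary}
\begin{proof}
By subtracting $\int_{T_0}^tF$, we may assume that $F=\sum\lambda_j^{-1}D_jf_j$, with given $f_j\in L^2_j\Hs_+$. We look for $G=G_*+\sum_jG_{\phi_j}$, with $G_*\in\Hs$ and $\phi_j\in L^2_j\Hs_+$, such that $\phi_j-L_jh_j=f_j$.

The map $(G_*,\phi)\mapsto(\phi_j-L_jh_j)_j$ is bounded between Hilbert spaces. Its adjoint sends $\chi_j\in L^2_j\Hs_-$ to $(-\Psi(T_0),r)$, where
$$\Psi(t)=\sum_j\int_t^{T_1}D_jL_j^*\chi_j\,d\tau_j,\qquad r_j=\chi_j-D_j^{-1}\Psi.$$
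Now $\Psi(T_1)=0$ and $\Psi'+\cL^*\Psi=-\sum\lambda_j^{-1}D_jL_j^*r_j$. By Proposition \ref{two},
$$\sum\|\chi_j\|_{L^2_j\Hs_-}\lesssim\|\Psi(T_0)\|+\sum\|r_j\|_{L^2_j\Hs_-}.$$
So the map is onto. The solution of minimal norm is linear in $f$, and is uniformly bounded.
\end{proof}

\subsection{Two regular families}
We use two classical facts about $-\Delta-5Q^4$. It has no positive eigenvalue in $L^2$ \cite{kato}. Its kernel in $\dot H^1$ is spanned by $\frac12Q+y\cdot\nabla Q$ and the $\partial_iQ$ \cite{rey}.

Choose $\Pi_j:\Hs\to\R^7$ with $\Pi_jE_{\ell_j}=\mathrm{Id}$, whose components are inner products with elements of $\mathcal U(C_c^\infty\times C_c^\infty)\subset C_c^\infty(\R\times\Sp)$. Then $\Pi_j$ and $\Pi_j\cA_{\ell_j}$ extend to bounded maps on $\Hs_-$.

\begin{lemma}\label{spec}
The families $K_{\ell_j}-E_{\ell_j}(\Pi_j\cA_{\ell_j}+\Pi_j)$ and $-(K_{\ell_j}+\Theta_{\ell_j})^*$ are regular.
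\end{lemma}
\begin{proof}
Drop the indices. Properties (1) and (2), with $n=2$ and $n=1$ respectively, follow from \eqref{wt}, \eqref{wt2} and \eqref{mean}. For the second family, note that $K^*=B^*VJ^*$, and that the mean of $B^*F$ is independent of $\theta$.

We first consider $\cA h=i\omega h$ with $h\in\Hs$. Let $(\varepsilon,\varepsilon_1)=\mathcal U^{-1}h$. Then
$$\varepsilon_1=(i\omega-\ell\cdot\nabla)\varepsilon,\qquad(i\omega-\ell\cdot\nabla)^2\varepsilon=\Delta\varepsilon+V\varepsilon.$$
Put $\gamma^2=(1-|\ell|^2)^{-1}$ and $\varepsilon(y)=e^{-i\omega\gamma^2\ell\cdot y}\varphi((\mathrm{Id}-\ell\otimes\ell)^{-1/2}y)$. Then $(-\Delta-5Q^4)\varphi=\gamma^2\omega^2\varphi$. If $\omega\ne0$, the first equation gives $\varepsilon\in L^2$, so $h=0$. If $\omega=0$, then $h\in\operatorname{span}\{e_0,\dots,e_3\}$.

An eigenfunction for the first family satisfies $(i\omega-\cA)h=Em$, with $m=-\Pi\cA h-\Pi h$. Applying $\Pi$ gives $(1+i\omega)\Pi h=0$. So it suffices to show $h\in\operatorname{Ran}E$.

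By \eqref{modes}, $\cA$ is nilpotent on $\operatorname{Ran}E$. If $\omega\ne0$, then $(i\omega-\cA)(h-Em')=0$ for some $m'$, and so $h=Em'$. If $\omega=0$, then $Em=\partial_z\cM h$ has mean zero, so $\beta=\alpha=0$. Then $\cA(h-\xi\cdot\partial_pg)=0$, and again $h\in\operatorname{Ran}E$.

An eigenfunction for the second family satisfies $\cM\partial_z\psi+\Theta\psi=i\omega\psi$ for some real $\omega$. In particular, $\partial_z\psi\in\Hs$. If $\omega\ne0$, then $\tilde\psi=\psi-\Theta\psi/(i\omega)$ satisfies $\cM\partial_z\tilde\psi=i\omega\tilde\psi$. So $\cA\partial_z\tilde\psi=-i\omega\partial_z\tilde\psi$, and $\tilde\psi=0$. Applying $\Theta$ gives $\Theta\psi=0$, and hence $\psi=0$.

If $\omega=0$, write $\Theta\psi=\alpha\cdot\theta g$. By \eqref{modes}, $\partial_z\psi+\alpha\cdot\partial_pg\in\ker\cA$. So $\partial_z\psi=E(\beta,\xi,\alpha)$ for some $\beta,\xi$. This has mean zero, so $\beta=\alpha=0$. Then $\psi=\xi\cdot\theta g=\Theta\psi=0$.
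\end{proof}

\section{Construction of the Ansatz}
The first two subsections apply to any $\kappa$-configuration. They are used in both directions of Theorem \ref{mainthm}.

\subsection{Nonlinear error terms}
The size of the interaction between solitons is measured by
$$\fh=\sum_k\Big(\|\lambda_k^{1/2}/t\|_{L^2(I)}+\sup_I(\lambda_k/|t|)^{1/2}\Big),\qquad\fs(t,x)=\sum_k\frac{\lambda_k^{1/2}}{|t|+|x|}.$$
Write $\lambda_k^{1/2}$ as the integral of $\frac12\lambda_k^{-1/2}\beta_k$, starting from the endpoint of $I$ closer to zero. The Hardy operator $\mu\mapsto t^{-1}\int_0^t\mu$ has a Mellin symbol of modulus $|\frac12+i\nu|^{-1}$. So, for $\Omega\ge1$,
\begin{equation}\label{hardy}\fh\lesssim\sum_k\Big(\sup_I(\lambda_k/|t|)^{1/2}+\Omega^{-1}\|\beta_k\|_{L^2_k}+\|P_\Omega(\mathbf 1_I\lambda_k^{-1/2}\beta_k)\|_{L^2}\Big).\end{equation}
In particular, $\fh\lesssim\kappa^{1/2}$. Direct computation gives
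\begin{equation}\label{sest}\|\fs\|_{L^2L^\infty}\lesssim\fh,\qquad\|\fs\|_{L^5L^{10}}^5\lesssim\fh^5.\end{equation}
For a function $\varphi(t,x)$, let $\|\varphi\|_{(j)}$ be the norm of $\jb y^{-2}\lambda_j^{1/2}\varphi(t,X_j+\lambda_jy)$ in $L^2_j(L^2_y\cap L^3_y)$. By scaling, \eqref{wt} and \eqref{wt2},
\begin{equation}\label{loc}\begin{gathered}
\|\varphi\|_{(j)}\lesssim\|\varphi\|_{L^2L^\infty},\qquad\|[G]\|_{(j)}\lesssim\|G\|_Z,\\
\|\cJ(S_j^4\varphi)\|_Y\lesssim\|\varphi\|_{(j)},\qquad\|\cJ F\|_Y\le\|F\|_{L^1L^2}.\end{gathered}\end{equation}
For $u=\sum S_j+\varepsilon+v$, put $\mathcal R=u^5-\sum S_j^5-5\sum S_j^4\varepsilon$. At each point, all but at most one of the $S_j$ are $O(\fs)$. So, for any $\eta\in(0,1]$, Young's inequality gives
\begin{equation}\label{nl}\begin{aligned}
|\mathcal R|&\lesssim\sum_jS_j^4(\eta|\varepsilon|+|v|+\fs)+C_\eta(|\varepsilon|+|v|+\fs)^5,\\
|\partial_\varepsilon\mathcal R|&\lesssim\eta\sum_jS_j^4+C_\eta(|\varepsilon|+|v|+\fs)^4.\end{aligned}\end{equation}

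\subsection{The momentum balance}
For $G\in Z$, let $\Gamma=\sum D_kg_{p_k}+G$ and $k_j=D_j^{-1}\Gamma-g_{p_j}$. Define
\begin{gather*}
\mathcal R_j=(Q_{p_j}+Bk_j)^5-Q_{p_j}^5-V_{p_j}Bk_j,\\
d_j=\jb{k_j,\theta g_{p_j}},\qquad\Phi_j=-\jb{k_j,\theta E_{p_j}m_j}-\int\mathcal R_j\nabla Q_{p_j}\,dy.
\end{gather*}
The leading part of the force $\Phi_j$ is given by the quadratic form
$$q_p(h)=-\tfrac12\int|Bh|^2\nabla V_p\,dy\in\R^3.$$

\begin{lemma}\label{mom}
We have $\|d_j-\jb{h_j,\theta g_{p_j}}\|_{L^2_j\cap L^\infty}\lesssim\fh$, and
\begin{equation}\label{force}\|\Phi_j-q_{p_j}(h_j)\|_{L^1_j}\lesssim(\|G\|_Z+\fh)(\|m_j\|_{L^1_j+L^2_j}+\fh)+\|G\|_Z^3+\|G\|_Z^5.\end{equation}
If $\Gamma'=\cJ([\Gamma]^5)+F$, then
\begin{equation}\label{balance}\partial_{\tau_j}\big(\mathcal P(p_j)+d_j\big)=\Phi_j+\lambda_j\jb{F,D_j(\theta g_{p_j})}.\end{equation}
\end{lemma}
\begin{proof}
We have $k_j=h_j+\sum_{k\ne j}D_j^{-1}D_kg_{p_k}$. So \eqref{overlap} gives the first claim, and also bounds the first term of $\Phi_j$.

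For the second term, write $Bk_j=\varepsilon+\sigma$, with $\varepsilon=Bh_j$. Then
$$|\mathcal R_j-10Q_{p_j}^3\varepsilon^2|\lesssim Q^3(|\varepsilon\sigma|+\sigma^2)+Q^2|\varepsilon|^3+|\varepsilon|^5+|\sigma|^5.$$
Multiply by $|\nabla Q_{p_j}|\lesssim\jb y^{-2}$, and integrate in $y$ and $\tau_j$. By \eqref{wt2} and Cauchy--Schwarz,
$$\iint\jb y^{-5}\varepsilon^2\lesssim\|G\|_Z^2,\qquad\iint\jb y^{-2}|\varepsilon|^5\lesssim\|G\|_Z^5.$$
H\"older's inequality then gives $\iint\jb y^{-4}|\varepsilon|^3\lesssim\|G\|_Z^3$.

The terms involving only $\sigma$ are bounded, in the original variables, by the sum over $k\ne j$ of
$$\iint(|S_j|^3S_k^2+|S_k|^5)\,\lambda_j^{-3/2}\Big\langle\frac{x-X_j}{\lambda_j}\Big\rangle^{-2}dx\,dt.$$
Split the $x$ integral according to whether $x$ is closer to $X_j$ or to $X_k$. The functions centered at the other point can then be estimated by their tails. This bounds the $x$ integral by $C(\lambda_j+\lambda_k)/t^2$, so these terms are $O(\fh^2)$. Cauchy--Schwarz for the mixed term completes the proof of \eqref{force}.

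For \eqref{balance}, drop $j$. By \eqref{frame} and \eqref{soleq},
$$\partial_\tau k=\cA_pk+\xi\cdot\theta\partial_zk+\beta(\tfrac12+z\partial_z)k+J\mathcal R_j+E_pm+\lambda D^{-1}F.$$
Pair this with $\theta g_p$, and use
$$\cA_p^*(\theta g_p)=0,\qquad J^*(\theta g_p)=-\nabla Q_p,\qquad\jb{E_pm,\theta g_p}=-\partial_\tau\mathcal P(p).$$
The two transport terms, after integration by parts, combine with $\jb{k,\theta\,\alpha\cdot\partial_pg_p}$ to give $-\jb{k,\theta E_pm}$.
\end{proof}

\subsection{Waves which exert a prescribed force}
Until the end of Section \ref{exact}, we set $L_j=K_{\ell_j}+\Theta_{\ell_j}$. In the next lemma, $j$ is fixed and omitted.

\begin{lemma}\label{waves}
There are $\omega>0$, and complex-valued $h^i\in\Hs_-$ and $\phi^i_\pm\in\Hs_+$, $1\le i\le6$, such that
$$\overline{\phi^i_\pm}=0,\qquad h^i=\rho^+(\omega)\phi^i_++\rho^-(\omega)\phi^i_-,\qquad\phi^i_++\phi^i_-=Lh^i.$$
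Moreover, there are continuous functions $a_i:\R^3\to[0,\infty)$ with $a_i(\sF)\lesssim|\sF|$ and $\sum_ia_i(\sF)q_\ell(h^i)=\sF$.
\end{lemma}
\begin{proof}
Let $A\in L^2(\Sp)$. Choose $\chi_0\in C_c^\infty(\R)$ with $\int\chi_0=0$ and $\int e^{iz}\chi_0=1$. The function $\phi=\omega A(\theta)\chi_0(\omega z/c)$ has mean zero, and
$$h_{in}:=(\rho^+-\rho^-)\phi=A(\theta)e^{-i\omega z/c}.$$
If $h=\rho^+JF$, applying $B$ to $(i\omega+c\partial_z)h=JF$ gives $i\omega Bh=J^*(ch)$. By \eqref{wt} and \eqref{wt2}, the operator $B\rho^+JV$ therefore has norm $O(1/\omega)$ on $\jb y^2L^2$. For large $\omega$, we can thus solve $\varepsilon=Bh_{in}+B\rho^+J(V\varepsilon)$ in that space.

The function $h=h_{in}+\rho^+J(V\varepsilon)$ satisfies $Bh=\varepsilon$ and $\cA h=i\omega h$. Pairing with $\theta g$ gives $\Theta h=0$, so $Lh=Kh$. Hence $h$, $\phi_+=Kh+\phi$ and $\phi_-=-\phi$ satisfy the three identities.

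It remains to choose $A$. Fix $\zeta\ne0$ so small that $\int V\cos(\zeta\cdot y)dy>0$. The vectors $-\omega\theta/c$ fill out an ellipsoid which encloses a ball of radius $\omega/2$. For large $\omega$, this ellipsoid contains points $\zeta_1,\zeta_2$ with $\zeta_1-\zeta_2=\zeta$. Let $A$ approximate a combination of two point masses. Then $Bh_{in}$ is uniformly bounded, and is as close as we wish in $\jb y^2L^2$ to $e^{i\zeta_1\cdot y}\pm ie^{i\zeta_2\cdot y}$. The squared modulus of this function is $2\pm2\sin(\zeta\cdot y)$. So, up to an arbitrarily small error,
$$q_\ell(h)=\pm\zeta\int V\cos(\zeta\cdot y)dy+O(1/\omega).$$

Take $\zeta$ along each coordinate axis, use both signs, and fix $\omega$ large. The six resulting vectors $q_\ell(h^i)$ contain a basis, and satisfy a relation $\sum\nu_iq_\ell(h^i)=0$ with all $\nu_i>0$. To obtain $a_i(\sF)$, expand $\sF$ in the basis, and add $C|\sF|\nu_i$ to the $i$th coefficient, with $C$ large.
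\end{proof}

\subsection{The ansatz}
Assume (ii) of Theorem \ref{mainthm}. We may suppose that $(\lambda_j,X_j)\in\Lambda$. Set $p_j=X_j'$, so that $\xi_j=0$. By \eqref{adm} and \eqref{sep}, $p_j\to\ell_j$. With all norms taken over $[T_0,T_+)$, let
$$\delta^2=\sum_j\Big(\sup\Big(\frac{\lambda_j}{|t|}+\Big|\frac{X_j}t-\ell_j\Big|+|p_j-\ell_j|\Big)+\|\beta_j\|_{L^2_j}^2+\|\alpha_j\|_{L^1_j}\Big).$$
By \eqref{adm}, $\delta\to0$ as $T_0\to T_+$. On every $I=[T_0,T_1]$, we have a $C\delta$-configuration, with $\fh+\|m_j\|_{L^1_j+L^2_j}\lesssim\delta$.

Let $\tau_*$ be large. For each $j$, divide $I$ into finitely many \emph{blocks} $I_{j,n}=\{6n\tau_*\le\tau_j<6(n+1)\tau_*\}$, and one final, shorter interval. Assign a vector $\sF_{j,n}\in\R^3$ to each block, and put $|\sF|=\sum_{j,n}|\sF_{j,n}|$. Fix a real $\chi\in C_c^\infty(0,1)$ with $\int\chi^2=2$. Using the objects which Lemma \ref{waves} provides for the index $j$, define
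\begin{gather*}
s_{j,i}(\tau_j)=\sum_n\Big(\frac{a_i(\sF_{j,n})}{\tau_*}\Big)^{1/2}\chi\Big(\frac{\tau_j}{\tau_*}-6n-i+1\Big),\\
f_j^\pm=\sum_is_{j,i}\operatorname{Re}(e^{i\omega\tau_j}\phi^i_\pm),\qquad h_j^{main}=\sum_is_{j,i}\operatorname{Re}(e^{i\omega\tau_j}h^i).
\end{gather*}
(In the exponentials, $i$ is the imaginary unit.) Our ansatz is $\sum D_jg_{p_j}+G^0$, where
$$G^0(t)=\sum_j\Big(\int_{T_0}^tD_jf_j^+d\tau_j-\int_t^{T_1}D_jf_j^-d\tau_j\Big).$$

\begin{lemma}\label{ansatz}
We have $\|G^0\|_Z+\|h_j^{main}\|_{L^2_j\Hs_-}\lesssim|\sF|^{1/2}$, uniformly in $\tau_*$. Given $\eta>0$, if $\tau_*$ is large and $\delta$ is small, then
\begin{gather*}
\|(G^0)'-\cL G^0\|_Y+\sum_j\|\jb y^{-5/2}B(D_j^{-1}G^0-h_j^{main})\|_{L^2_jL^2_y}\le\eta|\sF|^{1/2},\\
\sum_{j,n}\Big|\int_{I_{j,n}}q_{\ell_j}(h_j^{main})d\tau_j-\sF_{j,n}\Big|\le\eta|\sF|.
\end{gather*}
\end{lemma}
\begin{proof}
For fixed $j$, the bumps have disjoint supports. So $\|s_{j,i}\|_{L^2_j}+\tau_*\|\partial_{\tau_j}s_{j,i}\|_{L^2_j}\lesssim|\sF|^{1/2}$, and Lemma \ref{basic} gives the first claim.

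Let $\sa$ be compact. We claim that
\begin{equation}\label{approx}\|\sa(D_j^{-1}G^0-h_j^{main})\|_{L^2_j}=o(1)|\sF|^{1/2}\qquad\text{as }\tau_*\to\infty,\ \delta\to0.\end{equation}
The terms of $G^0$ with index $k\ne j$ satisfy this bound by Lemma \ref{inter}(a), because $\overline{f_k^\pm}=0$. The $j$th term contributes $\sa(T^+f_j^++T^-f_j^-)$. By Lemma \ref{freeze}, we may replace $T^\pm$ by the multipliers $\rho^\pm$. The function $\omega'\mapsto\sa(\rho^+(\omega')\phi_+^i+\rho^-(\omega')\phi_-^i)$ is bounded and continuous, and equals $\sa h^i$ at $\omega$. Plancherel's theorem and the bound on $\partial_{\tau_j}s_{j,i}$ give \eqref{approx}.

Apply \eqref{approx} with $\sa=\jb y^{-5/2}B$ and with $\sa=L_j$. Since $f_j^++f_j^-=L_jh_j^{main}$, this proves the second claim.

Finally, $q_{\ell_j}(\operatorname{Re}(e^{i\omega\tau}h^i))$ is $\frac12q_{\ell_j}(h^i)$ plus a term which oscillates with frequency $2\omega$. Integrating by parts, the integral over $I_{j,n}$ is $\sum_ia_i(\sF_{j,n})\big(q_{\ell_j}(h^i)+O(1/\tau_*)\big)$. This gives the last claim.
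\end{proof}

\section{Constructing the Exact Solution}\label{exact}
\subsection{The iteration}
We choose constants in the following order: $M$ large, then $\tau_*$ so that Lemma \ref{ansatz} holds with $\eta=1/M$, and then $T_0$ so that $\delta$ is small. The constants $C$ below are independent of $M$, $\tau_*$, $\delta$ and $T_1$.

Let $\mathcal C$ be the closed convex set of pairs $(\sF,d^*)$, with $d_j^*\in L^2_j(I;\R^3)$, such that
$$|\sF|\le M^2\delta^2,\qquad\sum_j\|d_j^*\|_{L^2_j}\le\delta.$$
For such a pair, we consider the equation
\begin{equation}\label{forced}G'=\cJ\Big(u^5-\sum_jS_j^5\Big)+\sum_j\lambda_j^{-1}D_j\big(E_{p_j}m_j+\fd_j\cdot b_{p_j}\big),\qquad\fd_j=d_j-d_j^*.\end{equation}
Here $u=\sum S_j+[G]$, and $d_j$ is determined by $G$ as in Lemma \ref{mom}. By \eqref{soleq}, this is \eqref{slw} with the artificial force $F=\sum\lambda_j^{-1}D_j(\fd_j\cdot b_{p_j})$.

Write the right-hand side of \eqref{forced} as $\cL G+\mathcal N(G)$. By \eqref{sest}, \eqref{loc}, \eqref{nl} and Lemma \ref{mom}, $\|\mathcal N(0)\|_Y\le C\delta$. The part of $\fd_j\cdot b_{p_j}$ which is linear in $G$ is $\Theta_{p_j}h_j$, and $|p_j-\ell_j|\le\delta^2$. Hence, by \eqref{nl}, the Lipschitz constant of $\mathcal N:Z\to Y$ on the ball $\|G\|_Z\le CM\delta$ tends to zero with $\delta$.

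By Lemma \ref{spec}, Corollary \ref{solve} applies. The map
$$G^1\mapsto\mathcal S\big(\mathcal N(G^0+G^1)-(G^0)'+\cL G^0\big)$$
is then a contraction on a ball $\|G^1\|_Z\le C\delta$. We obtain a solution $G=G^0+G^1$ of \eqref{forced}, with $\|G\|_Z\le CM\delta$. It depends continuously on $(\sF,d^*)$.

Let $\Psi_j=\Phi_j-\partial_{\tau_j}\mathcal P(p_j)$. This is an element of $L^1_j$ which depends continuously on $G\in Z$. We have $\|\partial_{\tau_j}\mathcal P(p_j)\|_{L^1_j}\le C\delta^2$. Also, since $|\nabla V_p|\lesssim\jb y^{-5}$, the form $q_p$ is bounded in terms of $\|\jb y^{-5/2}Bh\|_{L^2}$. So \eqref{force}, Lemma \ref{ansatz} and the bound on $G^1$ give
\begin{equation}\label{psi}\|\Psi_j-q_{\ell_j}(h_j^{main})\|_{L^1_j}\le CM\delta^2,\qquad\|\Psi_j\|_{L^1_j}\le CM^2\delta^2.\end{equation}
Define
$$\tilde\sF_{j,n}=\sF_{j,n}-\int_{I_{j,n}}\Psi_j\,d\tau_j,\qquad\tilde d_j^*(\tau_j)=\int_{6n\tau_*}^{\tau_j}\Psi_j\quad\text{for }6n\tau_*\le\tau_j<6(n+1)\tau_*.$$
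The second formula is also used on the final interval. By \eqref{psi} and Lemma \ref{ansatz},
$$|\tilde\sF|\le CM\delta^2\le M^2\delta^2,\qquad\sum_j\|\tilde d_j^*\|_{L^2_j}\le C\tau_*^{1/2}M^2\delta^2\le\delta.$$
So $(\sF,d^*)\mapsto(\tilde\sF,\tilde d^*)$ is a continuous map of $\mathcal C$ into itself. Its range is precompact, since $\sF$ has finitely many components and the $\tilde d_j^*$ are bounded in $BV(I)$. By Schauder's theorem, it has a fixed point.

At the fixed point, $\Psi_j$ has integral zero on each block. Therefore $d_j^*$ is absolutely continuous on all of $I$, with $\partial_{\tau_j}d_j^*=\Psi_j$. By \eqref{balance} and \eqref{overlap},
$$\fd_j'=\frac{\fd_j}{\lambda_j}+\sum_{k\ne j}O\Big(\frac{\sqrt{\lambda_j\lambda_k}}{|t|\lambda_k}|\fd_k|\Big).$$
Since $\lambda_j/|t|\le\delta^2$, it follows that
$$\Big(\sum_j|\fd_j|^2\Big)'\ge\sum_j\frac{|\fd_j|^2}{\lambda_j}\ge\frac1{|t|}\sum_j|\fd_j|^2.$$
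The $\fd_j$ are bounded uniformly in $T_1$, by Lemma \ref{mom} and \eqref{psi}. Hence
\begin{equation}\label{vanish}\sum_j|\fd_j(t)|^2\le C\exp\Big(-\int_t^{T_1}\frac{ds}{|s|}\Big).\end{equation}

\subsection{Decomposition of the solution as in Theorem \ref{mainthm}}
Let $T_1\to T_+$ along a sequence. By \eqref{vanish}, the artificial force tends to zero in $\Hs$, locally uniformly in time. The Cauchy data with profile $\Gamma$ are bounded in $\mathcal H$. By the equation, they are locally equicontinuous in time with values in $L^2_{loc}\times H^{-1}_{loc}$. So a subsequence converges weakly in $\mathcal H$ at each time, and the first components converge in $L^5_{loc}$.

The limit $u$ solves \eqref{slw} in the sense of distributions. By Fatou's lemma, its remainder $G$ satisfies $\|G\|_Z\le CM\delta$ on $[T_0,T_+)$. In particular, $u^5\in L^1_{loc}L^2$, so $u$ is a solution in our sense.

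The function $G$ solves \eqref{forced} with $\fd_j=0$. By \eqref{loc} and \eqref{nl}, the $Y$ norm of $G'$ on $[t,t']$ tends to zero as $t,t'\to T_+$. By Lemma \ref{basic}, $G(t)$ converges in $\Hs$. Let $v_{rad}$ be the free wave whose profile is the limit. Since $p_j\to\ell_j$, we get \eqref{res}. This proves (ii)$\Rightarrow$(i).

\section{Necessity of the Admissibility Condition}
\subsection{Modulation}
Assume (i). Let $\Gamma$ and $\Gamma_{rad}$ be the profiles of $u$ and $v=v_{rad}$. We use the usual modulation argument to replace the given parameters by equivalent ones, and to choose $p_j(t)\to\ell_j$, so that
$$G=\Gamma-\Gamma_{rad}-\sum_jD_jg_{p_j}\quad\text{satisfies}\quad\Pi_jh_j=0,\qquad\|G(t)\|\to0.$$
Indeed, consider the Jacobian of these $7N$ conditions with respect to $(\log\lambda_j,X_j/\lambda_j,p_j)$. Its diagonal blocks are $\Pi_jE_{\ell_j}+o(1)$, up to signs. Its other blocks are $o(1)$, by \eqref{overlap}. So the implicit function theorem applies for $t$ near $T_+$. The resulting parameters are $C^1$, because the conditions test $\vec u$ against smooth, compactly supported functions.

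With $\varepsilon=[G]$, we have
\begin{equation}\label{geq}G'=\cJ\Big(5\sum_jS_j^4\varepsilon+\mathcal R\Big)+\sum_j\lambda_j^{-1}D_jE_{p_j}m_j.\end{equation}

\subsection{Square integrability of the modulation parameters}
In this subsection, $o(1)$ tends to zero as $T_0\to T_+$, uniformly in $T_1$. It may depend on the constants $\eta,\Omega,\kappa$, which are chosen in that order. On $I=[T_0,T_1]$, we make the bootstrap assumption
\begin{equation}\label{boot}\|\varepsilon\|_{L^5L^{10}}+\sum_j\|m_j\|_{L^2_j}\le\kappa.\end{equation}
For $T_0$ near $T_+$, we then have a $C\kappa$-configuration. Put $\mathcal Z=\|G\|_Z+\sum\|m_j\|_{L^2_j}$, which is finite. We will show that $\mathcal Z=o(1)$.

First, we note that
\begin{equation}\label{vsmall}\|v\|_{(j)}+\|v\|_{L^5L^{10}}+\|\fs\|_{L^5L^{10}}=o(1).\end{equation}
For $v$, split it into a free wave with $C_c^\infty$ data and one with small energy. The first belongs to $L^2(\R;L^\infty)$, and Lemma \ref{basic} applies to the second. For $\fs$, use $\|\fs\|^5_{L^5L^{10}}\lesssim\fh^2\sum_k\sup_I(\lambda_k/|t|)^{3/2}$.

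Next, differentiate $\Pi_jh_j=0$, using \eqref{frame} and \eqref{geq}. This gives
\begin{equation}\label{modeq}m_j=-\Pi_j\cA_{\ell_j}h_j+r_j,\qquad\|r_j\|_{L^2_j}\lesssim\fh+(\eta+o(1))\mathcal Z+o(1).\end{equation}
To verify the bound, we list the terms in $r_j$.
\begin{itemize}
\item Replacing $p_j$ by $\ell_j$ costs $o(1)(\|h_j\|_{\Hs_-}+|m_j|)$.
\item The transport terms containing $\beta_j$ and $\xi_j$ are $O(|m_j|\,\|h_j\|)=o(1)|m_j|$.
\item For $k\ne j$, the term $(\lambda_j/\lambda_k)\Pi_jD_j^{-1}D_kE_{p_k}m_k$ has $L^2_j$ norm at most $C\sup_I(\lambda_j/|t|)\|m_k\|_{L^2_k}$, by \eqref{overlap}.
\item The remaining terms are integrals of $\mathcal R+5\sum_{k\ne j}S_k^4\varepsilon$, rescaled to the $j$th frame, against test functions supported in a fixed ball. On this ball, the rescaled $\fs$ and $S_k$ are $o(1)$. We use \eqref{sest}, \eqref{loc}, \eqref{nl} and \eqref{vsmall}. For the quintic terms, we also use $\int|\varphi|^5\le\|\varphi\|_{L^6}^4\|\varphi\|_{L^3}$ on the ball, with $\|\varepsilon\|_{L^6}=o(1)$ and $\|v\|_{L^6}=O(1)$.
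\end{itemize}

Now let $L_j=K_{\ell_j}-E_{\ell_j}(\Pi_j\cA_{\ell_j}+\Pi_j)$. Since $\Pi_jh_j=0$,
$$G'-\cL G=\cJ\mathcal R+\sum_j\lambda_j^{-1}D_j\big((K_{p_j}-K_{\ell_j})h_j+(E_{p_j}-E_{\ell_j})m_j+E_{\ell_j}r_j\big).$$
Its $Y$ norm is $\lesssim\fh+(\eta+C_\eta\kappa^4+o(1))\mathcal Z+o(1)$. Apply Lemma \ref{spec}, Proposition \ref{two} and \eqref{modeq}. Taking $\eta$ small, and then $\kappa$ small, we obtain
\begin{equation}\label{first}\mathcal Z\le C_1\fh+o(1),\end{equation}
with $C_1$ independent of $\kappa$.

It remains to estimate $\fh$. By \eqref{nl} with $\eta=1$, we can write \eqref{geq} as
$$G'=\sum_j\lambda_j^{-1}D_jf_j+F_0,\qquad f_j=E_{\ell_j}m_j+J\varphi_j.$$
Here $\varphi_j$ is the rescaled part of the nonlinearity which is dominated by $S_j^4(|\varepsilon|+|v|+\fs)$. The term $F_0$ contains the quintic part and the terms $(E_{p_j}-E_{\ell_j})m_j$. Thus
$$\|f_j\|_{L^2_j\Hs_+}\lesssim\mathcal Z+\fh+o(1),\qquad\Big\|\sum_jO_{f_j}\Big\|\lesssim\|G(T_0)\|+\|G(T_1)\|+\|F_0\|_Y\lesssim(\kappa^4+o(1))\mathcal Z+o(1).$$
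The mean of $f_j$ is that of $E_{\ell_j}m_j$. By \eqref{mean}, Lemma \ref{inter}(b) applies with $n=2$, and $\mathbf 1_I\lambda_j^{-1/2}\beta_j$ is a fixed linear functional of $\mu_{f_j}(t,\cdot)$. Inserting the result into \eqref{hardy} gives
$$\fh\le\big(C\Omega^{-1}+C_\Omega\kappa^4+o_\kappa(1)+o(1)\big)(\mathcal Z+\fh)+o(1).$$
Choose $\Omega$ large in terms of $C_1$, and then $\kappa$ small. Together with \eqref{first}, this gives $\mathcal Z+\fh=o(1)$.

The left-hand side of \eqref{boot} is continuous in $T_1$, and vanishes when $T_1=T_0$. So, for $T_0$ near $T_+$, \eqref{boot} holds for all $T_1<T_+$, and $\mathcal Z+\fh$ is finite on $[T_0,T_+)$. In particular,
$$\int_{T_0}^{T_+}\frac{\lambda_j'^2}{\lambda_j}dt=\|\beta_j\|_{L^2_j}^2<\infty,\qquad\xi_j\in L^2_j.$$

\subsection{The trajectories}
Apply Lemma \ref{mom} to $G+\Gamma_{rad}$, which has finite $Z$ norm, with $F=0$. We get $d_j\in L^2_j\cap L^\infty$ and $\Phi_j\in L^1_j$. By \eqref{balance}, the function $\tilde p_j=\mathcal P^{-1}(\mathcal P(p_j)+d_j)$ has bounded variation. Dropping $j$, we have shown that
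$$X'=\tilde p+\zeta,\qquad\tilde p\in BV,\qquad\zeta\in L^2(d\tau).$$
By \eqref{sep}, $\tau$ ranges over all of $[0,\infty)$.

The function $w=|\zeta|+|\beta|+(1+\tau)^{-1}$ is in $L^2(d\tau)$, but not in $L^1(d\tau)$. Choose a nonincreasing function $\eta(\tau)\in(0,1]$ which tends to zero so slowly that $\int w^2\eta^{-1}d\tau<\infty$. Define $\tau^0=0$ and $\tau^{n+1}$ by
$$\int_{\tau^n}^{\tau^{n+1}}w\,d\tau=\eta(\tau^n).$$
Then $\tau^n\to\infty$. Let $U(t)=\int_{T_0}^t\zeta\,ds$. Let $\tilde U$ be affine in $t$ between the times corresponding to the $\tau^n$, and equal to $U$ at these times.

On the $n$th interval, $\lambda$ varies by at most a factor of $e$, because $\partial_\tau\log\lambda=\beta$. Since $dt=\lambda\,d\tau$, on this interval we have
$$|U-\tilde U|\lesssim\eta(\tau^n)\lambda,\qquad|\tilde U'|\lesssim\frac{\eta(\tau^n)}{\tau^{n+1}-\tau^n}\le\frac1{\eta(\tau^n)}\int_{\tau^n}^{\tau^{n+1}}w^2d\tau\le\int_{\tau^n}^{\tau^{n+1}}\frac{w^2}\eta d\tau,$$
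where we used Cauchy--Schwarz. The slopes of $\tilde U$ are thus summable, so $\tilde U'$ has bounded variation. Therefore $\tilde X=X-U+\tilde U$ satisfies $|\tilde X-X|=o(\lambda)$, and $\tilde X'=\tilde p+\tilde U'$ has bounded variation.

Finally, mollify $\lambda$ and $\tilde X$ using a locally finite partition of unity, with widths which decrease sufficiently fast as $t\to T_+$. This gives an equivalent smooth pair which satisfies \eqref{adm}. Thus (i)$\Rightarrow$(ii), and Theorem \ref{mainthm} is proven.\qed

\end{document}
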